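# The integral Tate conjecture for cubic fourfolds over the ground field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth cubic fourfold over a finite field $k$. We prove the integral Tate conjecture for codimension 2 cycles over $k$ itself, in every characteristic and at every prime, including the characteristic. The main point is the vanishing of $H^3_{\rm nr}(X,\mathbb Q/\mathbb Z(2))$, which answers a question of Colliot-Thélène. We also show that finite fields are the only finitely generated fields over which codimension 2 cycles satisfy Galois descent on all smooth cubic fourfolds.

## 1. Introduction

Let $X\subset\mathbb P^5_k$ be a smooth cubic hypersurface. Let $\bar k$ be a separable closure of $k$, and put $G=\mathrm{Gal}(\bar k/k)$ and $\bar X=X_{\bar k}$. For $k$ finitely generated and $\ell\ne\operatorname{char}k$, put
$$Z_\ell(X)=\operatorname{coker}\big(CH^2(X)\otimes\mathbb Z_\ell\to H^4(\bar X,\mathbb Z_\ell(2))^G\big).$$

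### Known results

* The rational Tate conjecture says that $Z_\ell(X)$ is finite. It is due to André [An] in characteristic 0, to Charles [Ch] over finite fields of characteristic at least 5, and to Madapusi Pera [MP] in odd characteristic. Finite fields of characteristic 2 are treated by Auel, Kulkarni, Petok and Weinbaum [AKPW, §4].
* Voisin [Vo] proved the integral Hodge conjecture for complex cubic fourfolds.
* Charles and Pirutka [CP] proved that, if $\operatorname{char}k\neq2,3$, every integral Tate class is a $\mathbb Z_\ell$-combination of cycles defined **over the algebraic closure**. They point out an obstruction to making their method work over a finite ground field.
* Over a finite field, $Z_\ell(X)=0$ is equivalent to $H^3_{\rm nr}(X,\mathbb Q_\ell/\mathbb Z_\ell(2))=0$. This is known for odd $\ell$, because a cubic containing a line has a unirational parametrization of degree 2. The case $\ell=2$ is posed as an open question by Colliot-Thélène [CT1, Remarque 5.3], [CT2, Problème 5.9].

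The analogous vanishing fails for some geometrically rational varieties over finite fields [Pi]. So the passage from $\bar k$ to $k$ is not formal.

### New results

**Theorem A.** *Let $X$ be a smooth cubic fourfold over a finite field $k$ of any characteristic $p$.*

1. *$H^3_{\rm nr}(X,\mathbb Q/\mathbb Z(2))=0$, the $p$-primary part included.*
2. *The map $CH^2(X)\to CH^2(\bar X)^G$ is an isomorphism.*
3. *For every $\ell\neq p$, the cycle map $CH^2(X)\otimes\mathbb Z_\ell\to H^4(X,\mathbb Z_\ell(2))=H^4(\bar X,\mathbb Z_\ell(2))^G$ is an isomorphism.*
4. *The cycle map $CH^2(X)\otimes\mathbb Z_p\to H^4_{\rm cris}(X/W(k))^{\varphi=p^2}$ is an isomorphism.*

*Assertion 1 also holds over every algebraically closed field of characteristic $p$.*

The essential new case is the prime 2, both for odd $p$ and for $p=2$. The proof treats all primes at once. The rational Tate conjecture is used only for surjectivity in assertions 3 and 4.

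The second theorem shows that the restriction to finite fields is necessary, and bounds the defect over other fields.

**Theorem B.**

1. *Over every infinite finitely generated field $k$ there is a smooth cubic fourfold $X$ for which $CH^2(X)\to CH^2(\bar X)^G$ is not surjective and, if $\operatorname{char}k\ne3$, for which $Z_3(X)\neq0$.*
2. *There is a smooth cubic fourfold $X$ over a number field with $Z_2(X)\ne0$.*
3. *Let $X$ be a smooth cubic fourfold over a finitely generated field of characteristic different from 2. Then $Z_2(X)\simeq(\mathbb Z/2)^r$ with $r\le2$, and $Z_\ell(X)=0$ for $\ell\geq5$ different from the characteristic.*

### Method

An integral class on $X$ gives a line bundle on the variety of lines of $X$. The proof of Theorem A then has three steps.

* We lift $X$ and this line bundle to characteristic 0 *without enlarging the residue field* (§4). This adapts arguments of Deligne [De2] and Ogus [Og] for K3 surfaces.
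* We realize the lifted class by a family of complexes parametrized by a projective variety $M$ over a $p$-adic field (§5). The use of moduli of stable objects to produce integral cycles over $\mathbb C$ comes from [BLMNPS].
* We do not control the reduction of $M$. However, its cohomology is pure, and this forces *every* model of $M$ to have points over all large extensions of $k$ (§6). This step is in the spirit of Esnault [Es].

## 2. Hodge cohomology and the variety of lines

In this section $k$ is any field. Let $h$ be the hyperplane class. The variety of lines $F$ of $X$ is a smooth projective geometrically connected fourfold, and it varies smoothly with $X$ [AK]. Let $P\subset F\times X$ be the universal line, with projections $\pi:P\to F$ and $\rho:P\to X$. Put $\Phi=\pi_*\rho^*$. Since $\pi$ is a $\mathbb P^1$-bundle, $\Phi$ is defined in any cohomology theory with a projective bundle formula, by
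$$\rho^*x=\pi^*y+h\cdot\pi^*\Phi(x).\tag{2.1}$$

Over $\mathbb C$, the map $\Phi:H^4(X,\mathbb Z(2))\to H^2(F,\mathbb Z(1))$ is an isomorphism of Hodge structures [BD]. By smooth proper base change, over any field
$$\Phi:H^4(\bar X,\mathbb Z_\ell(2))\xrightarrow{\ \sim\ }H^2(\bar F,\mathbb Z_\ell(1)).\tag{2.2}$$

For a smooth cubic fourfold over any base, Hodge cohomology is locally free and commutes with base change, and the Hodge spectral sequence degenerates [De1, Théorème 1.5]. We have $h^{2,2}=21$, and the only nonzero $h^{i,j}$ with $i\neq j$ are $h^{3,1}=h^{1,3}=1$. We write $\langle\ ,\ \rangle$ for the intersection pairing and $\mathrm{Fil}$ for the Hodge filtration on $H^4_{\rm dR}$. Thus $\mathrm{Fil}^3$ has rank one and $\mathrm{Fil}^2=(\mathrm{Fil}^3)^\perp$.

The next two lemmas are classical over $\mathbb C$. We prove them because we need them in characteristics 2 and 3.

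**Lemma 2.1.** *The class $h^2\in H^2(X,\Omega^2_X)$ is nonzero. Let $\omega$ generate $H^1(X,\Omega^3_X)$, and let*
$$\kappa:H^0(\mathbb P^5,\mathcal O(3))\to H^1(X,T_X)\to H^2(X,\Omega_X^2)$$
*be the Kodaira–Spencer map followed by contraction with $\omega$. Then the image of $\kappa$ is $(h^2)^\perp$.*

*Proof.* Write $\mathbb P=\mathbb P^5$. We use Bott's formulas for $\Omega^i_{\mathbb P}(n)$, which hold in every characteristic.

The map $H^2(\Omega^2_{\mathbb P})\to H^2(\Omega^2_{\mathbb P}|_X)$ is injective because $H^2(\Omega^2_{\mathbb P}(-3))=0$. The kernel of $H^2(\Omega^2_{\mathbb P}|_X)\to H^2(\Omega^2_X)$ is a quotient of $H^2(\Omega^1_X(-3))$. This group lies between $H^2(\Omega^1_{\mathbb P}(-3)|_X)=0$ and $H^3(\mathcal O_X(-6))=0$. Hence $h^2\ne0$.

The Kodaira–Spencer map is surjective because $H^1(T_{\mathbb P}|_X)=0$. Identify $\Omega^3_X=T_X(-3)$ and $\Omega^2_X=(\Lambda^2T_X)(-3)$. Let $e\in H^1(T_X(-3))$ be the class of the normal bundle sequence. Up to sign, the product with $e$ is the connecting map $H^1(T_X)\to H^2(\Omega^2_X)$ of
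$$0\to(\Lambda^2T_X)(-3)\to(\Lambda^2T_{\mathbb P})(-3)|_X\to T_X\to0 .$$
Its cokernel embeds in $H^2(\Omega^3_{\mathbb P}(3)|_X)\simeq H^3(\Omega^3_{\mathbb P})=k$. So $e$ is a nonzero multiple of $\omega$, and $\kappa$ has rank at least 20.

Finally, in the universal family $h^2$ is horizontal and orthogonal to $\mathrm{Fil}^3$. Differentiating shows that the image of $\kappa$ lies in $(h^2)^\perp$, which has dimension 20. ∎

**Lemma 2.2.** *We have $H^1(F,\mathcal O_F)=H^3(F,\mathcal O_F)=0$, and $\Phi:H^3(X,\Omega^1_X)\to H^2(F,\mathcal O_F)$ is an isomorphism.*

*Proof.* Let $\tau:B\to X$ be the $\mathbb P^3$-bundle of pairs $(x,l)$, where $l$ is a line tangent to $X$ at $x$. Let $\xi$ be the dual of the tautological subbundle of $\tau^*T_X$. Then $R\tau_*\xi=\Omega^1_X$.

The cubic forms on $l$ vanishing to order at least 2 at $x$ form a rank 2 bundle $E$ on $B$, with graded pieces $\xi^2(3h)$ and $\xi^3(3h)$. The equation of $X$ gives a section of $E$ whose zero scheme is $P$. As $P$ has codimension 2 in $B$, the Koszul complex gives an exact sequence
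$$0\to\xi^{-4}(-6h)\to E^\vee\otimes\xi\to\xi\to\xi|_P\to0 .$$
The second term is acyclic, since $R\tau_*\xi^{-1}=R\tau_*\xi^{-2}=0$. The first term is the canonical bundle of $B$, so it has cohomology only in degree 7. Moreover $\xi|_P=\Omega^1_{P/F}$. For $i\le4$ we therefore get
$$H^i(X,\Omega^1_X)\xrightarrow{\ \sim\ }H^i(P,\Omega^1_{P/F})=H^{i-1}(F,\mathcal O_F).$$
This map is induced by $\rho^*\Omega^1_X\to\Omega^1_P\to\Omega^1_{P/F}$, so it is $\Phi$. ∎

By base change and Nakayama's lemma, Lemma 2.2 also holds for a smooth cubic fourfold over an Artinian local ring.

## 3. The lattice of integral classes

In §§3–4, the field $k$ is finite or algebraically closed, of characteristic $p>0$.

Let $N(X)=H^4_{\text{ét}}(X,\mathbb Z(2))$ be étale motivic cohomology. On the étale site we have $\mathbb Z/\ell^r(n)=\mu_{\ell^r}^{\otimes n}$ for $\ell\neq p$, and $\mathbb Z/p^r(n)=W_r\Omega^n_{\log}[-n]$ by [GL]. There is an exact sequence [Ka, Proposition 2.9]
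$$0\to CH^2(X)\to N(X)\to H^3_{\rm nr}(X,\mathbb Q/\mathbb Z(2))\to0.\tag{3.1}$$
In particular $N(X)_{\mathbb Q}=CH^2(X)_{\mathbb Q}$. Our goal is to prove that $N(X)=CH^2(X)$.

The projective bundle formula holds in étale motivic cohomology, because it holds with coefficients $\mathbb Q$, $\mathbb Z/\ell$ and $\mathbb Z/p$ (see [Gr] for the last case). So (2.1) defines a map
$$\Phi:N(X)\to H^2_{\text{ét}}(F,\mathbb Z(1))=\operatorname{Pic}F .$$
An element $a\in N(X)$ has $\ell$-adic classes. It also has a de Rham class $a_{\rm dR}\in\mathrm{Fil}^2$, defined through $\Omega^2_{\log}[-2]\to\Omega^{\ge2}_X$. These realizations respect pullbacks and products, so they commute with $\Phi$.

**Lemma 3.1.**

1. *The maps $N(X)/\ell\to H^4(\bar X,\mu_\ell^{\otimes2})$, for $\ell\neq p$, and $N(X)/p\to H^4_{\rm dR}(X/k)$ are injective.*
2. *If $a_{\rm dR}\in k\,h^2$, then $a\in\mathbb Zh^2+pN(X)$.*
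3. *The group $N(X)$ is free of finite rank and injects into $H^4(\bar X,\mathbb Q_\ell(2))$. The class $h^2$ is part of a basis.*

*Proof.* (1) The group $N(X)/\ell$ embeds in $H^4(X,\mu_\ell^{\otimes2})$. The latter equals $H^4(\bar X,\mu_\ell^{\otimes2})^G$, because $\operatorname{cd}k\le1$ and $H^3(\bar X,\mu_\ell^{\otimes 2})=0$.

Similarly $N(X)/p$ embeds in $H^2(X,\Omega^2_{\log})$. Let $Z\Omega^2$ be the sheaf of closed 2-forms and $C$ the Cartier operator. We have an exact sequence of étale sheaves
$$0\to\Omega^2_{\log}\to Z\Omega^2\xrightarrow{1-C}\Omega^2\to0.\tag{3.2}$$
Since $H^1(\Omega^2)=0$, the group $H^2(\Omega^2_{\log})$ embeds in $H^2(Z\Omega^2)$.

The quotient of $\Omega^{\geq2}$ by $Z\Omega^2[-2]$ has cohomology sheaves only in degrees at least 3. By the Cartier isomorphism, its third hypercohomology group is $H^0(\Omega^3)=0$. Hence $H^2(Z\Omega^2)$ embeds in $\mathbb H^4(\Omega^{\ge2})=\mathrm{Fil}^2$.

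(2) Suppose $a_{\rm dR}=\lambda h^2$. By the last injection, this equality holds in $H^2(Z\Omega^2)$. Applying $1-C$ gives $(\lambda-\lambda^{1/p})h^2=0$ in $H^2(\Omega^2)$. So $\lambda\in\mathbb F_p$ by Lemma 2.1, and we conclude by (1).

(3) The $\ell$-primary torsion of $N(X)$ is a quotient of
$$H^3(X,\mathbb Q_\ell/\mathbb Z_\ell(2))=H^1(k,\mathbb Q_\ell/\mathbb Z_\ell(1))=0.$$
The $p$-torsion is a quotient of $H^1(\Omega^2_{\log})$. By (3.2) this group embeds in $H^1(Z\Omega^2)$, which vanishes because $H^0(d\Omega^2)\subset H^0(\Omega^3)=0$ and $H^1(\Omega^2)=0$. So $N(X)$ is torsion-free.

As $X$ is rationally chain connected, the argument of Bloch and Srinivas [BS] applies, with alterations in place of resolutions. It shows that the identity of $CH^2(\bar X)_{\mathbb Q}$ factors by correspondences through $\operatorname{Pic}(D)_{\mathbb Q}$, for some smooth projective $D$. On homologically trivial cycles it factors through $\operatorname{Pic}^0(D)_{\mathbb Q}$. The resulting idempotent of the Picard variety of $D$, up to isogeny, is zero, since its $\ell$-adic realization factors through $H^3(\bar X,\mathbb Q_\ell)=0$. Hence $N(X)\subset CH^2(X)_{\mathbb Q}$ injects into $H^4(\bar X,\mathbb Q_\ell(2))$.

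By (2.2), $N(X)$ then injects into $\operatorname{Pic}F$, which is finitely generated because $H^1(\mathcal O_F)=0$. Finally, $h^2$ is not divisible by any $\ell\ne p$ since $\langle h^2,h^2\rangle=3$. It is not divisible by $p$ by Lemma 2.1. ∎

## 4. Lifting with the same residue field

Put $W=W(k)$ and $\mathcal O_K=W[\varpi]/(\varpi^3-p)$. This is a complete discrete valuation ring with residue field $k$. Let $K$ be its fraction field.

**Proposition 4.1.** *Let $a\in N(X)$ with $a\notin\mathbb Zh^2+pN(X)$. Then $X$ lifts to a smooth cubic fourfold over $\mathcal O_K$ such that $L=\Phi(a)$ extends to the relative variety of lines.*

*Proof.* **Step 1: one equation.** Let $R=W[[t_1,\dots,t_{56}]]$. Lift the equation of $X$ to $W$ and add $\sum t_im_i$, where the $m_i$ are the cubic monomials. This defines a smooth cubic $\mathcal X/R$, with variety of lines $\mathcal F/R$.

Since $H^1(\mathcal O_F)=0$, the Picard scheme of $\mathcal F/R$ is unramified. Its completed local ring at $L$ is thus a quotient $R/I$. The obstruction to extending $L$ from $R/I$ to $R/\mathfrak m_RI$ lies in $H^2(\mathcal O_F)\otimes I/\mathfrak m_RI$, and $h^2(\mathcal O_F)=1$. By the universal property of $R/I$, this obstruction generates $I/\mathfrak m_RI$. So $I=(f)$ for some $f\in\mathfrak m_R$, as in [De2, §1].

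By Grothendieck's existence theorem, it suffices to find a zero of $f$ with coordinates in $\varpi\mathcal O_K$. Write
$$f\bmod p=f_1+f_2+\cdots$$
with $f_i\in k[t]$ homogeneous of degree $i$.

**Step 2: a criterion.** Let $\omega$ generate $\mathrm{Fil}^3H^4_{\rm dR}$ of the family over $k[[t]]$. Let $A$ be a finite local $k$-algebra with residue field $k$, whose maximal ideal $J$ carries nilpotent divided powers. Fix a local homomorphism $k[[t]]\to A$ of $k$-algebras.

Crystalline cohomology identifies $H^*_{\rm dR}(\mathcal X_A/A)$ with $H^*_{\rm dR}(X/k)\otimes A$, and likewise for $F$ and $P$. These identifications respect pullbacks, products and $h$, so they commute with $\Phi$. Let $\tilde a$ correspond to $a_{\rm dR}\otimes1$. We claim that
$$f\text{ maps to }0\text{ in }A\iff\langle\tilde a,\omega\rangle=0\text{ in }A.\tag{4.1}$$

The left side says that $L$ extends to $\mathcal F_A$. The obstruction to this is a class $o\in H^2(1+J\mathcal O_{\mathcal F_A})$. Consider the maps
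$$H^2(1+J\mathcal O_{\mathcal F_A})\xrightarrow{\ \log\ }H^2(J\mathcal O_{\mathcal F_A})\to H^2(\mathcal O_{\mathcal F_A}).$$
The first is bijective because the divided powers are nilpotent. The second is injective because $H^1(\mathcal O_F)=0$. By the construction of the crystalline Chern class [BO, §3], the image of $o$ is, up to sign, the image of $c_1^{\rm cris}(L)=\Phi(\tilde a)$ in $H^2(\mathcal O_{\mathcal F_A})$. By Lemma 2.2 over $A$, this image vanishes exactly when $\tilde a\in\mathrm{Fil}^2=\omega^\perp$. This proves (4.1).

We apply (4.1) to $A=k[s]/(s^2)$ and to $A=k[s,s']/(s^2,s'^2)$. Each is the quotient of a divided power polynomial algebra by the divided power ideal generated by the $n$-th divided powers of the variables, for $n\ge2$. So each carries nilpotent divided powers, also when $p=2$. The crystalline identification is given by Taylor's formula for the Gauss–Manin connection $\nabla$.

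**Step 3: the linear term.** For $u\in k^{56}$, substitute $t=su$. Then (4.1) reads
$$f_1(u)=0\iff\langle a_{\rm dR},(\nabla_u\omega)(0)\rangle=0.\tag{4.2}$$
By Griffiths transversality, $(\nabla_u\omega)(0)$ lies in $\mathrm{Fil}^2$. Its image in $H^2(\Omega^2_X)$ is $\kappa(u)$, up to a fixed sign.

Suppose that $f_1(u)\ne0$ for some $u$. Lift $u$ to $\tilde u\in W^{56}$. The restricted power series $\varpi^{-1}f(\varpi y\tilde u)$ in the variable $y$ has coefficients in $\mathcal O_K$ and reduces to $f_1(u)y$. Hensel's lemma gives the required zero.

**Step 4: the quadratic term.** Suppose now that $f_1=0$. By (4.2) and Lemma 2.1,
$$a_{\rm dR}=\lambda h^2+c\,\omega(0)\qquad\text{with }\lambda,c\in k.$$
Lemma 3.1(2) and the hypothesis on $a$ give $c\ne0$.

Let $b(u,u')=f_2(u+u')-f_2(u)-f_2(u')$. Substitute $t=su+s'u'$ in $k[s,s']/(s^2,s'^2)$. Then $f$ maps to $b(u,u')ss'$, while
$$\langle\tilde a,\omega\rangle=\langle a_{\rm dR},(\nabla_u\nabla_{u'}\omega)(0)\rangle\, ss'=-c\,\langle\kappa(u),\kappa(u')\rangle\, ss'.$$
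The last equality follows by differentiating the identities $\langle h^2,\omega\rangle=0$ and $\langle\omega,\nabla_{u'}\omega\rangle=0$.

By (4.1), the bilinear forms $b$ and $\langle\kappa(\cdot),\kappa(\cdot)\rangle$ vanish on the same pairs of vectors. So they have the same radical, and hence the same rank. The image of $\kappa$ is a hyperplane in a nondegenerate space of dimension 21, so this rank is at least 19.

Choose a complement to the radical of $b$. As $k$ is finite or algebraically closed, this complement contains a vector $u\neq0$ with $f_2(u)=0$. Choose $u'$ with $b(u,u')=1$, and lift both vectors to $W^{56}$. The constant and linear coefficients of $f$ are divisible by $p=\varpi^3$. Therefore
$$\varpi^{-2}f\big(\varpi(\tilde u+y\tilde u')\big)$$
is a restricted power series over $\mathcal O_K$, with reduction $y+f_2(u')y^2$. The simple root $y=0$ lifts by Hensel's lemma. ∎

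## 5. A family of complexes over a $p$-adic field

In §§5–6, $K$ is a finite extension of $\mathbb Q_p$ with residue field $k=\mathbb F_q$. Fix a prime $\ell\ne p$, an isomorphism $\bar K\simeq\mathbb C$, and a lift $\phi\in\mathrm{Gal}(\bar K/K)$ of the geometric Frobenius.

Call a smooth projective $K$-variety $M$ *pure* if, for every $i$, the eigenvalues of $\phi$ on $H^i(M_{\bar K},\mathbb Q_\ell)$ are algebraic numbers all of whose complex absolute values equal $q^{i/2}$.

### Results used over $\mathbb C$

Let $Y$ be a smooth complex cubic fourfold, and let $\mathrm{Ku}(Y)=\langle\mathcal O,\mathcal O(1),\mathcal O(2)\rangle^\perp\subset D^b(Y)$. Its Mukai lattice [AT] is
$$\widetilde H=\{v\in K_{\rm top}(Y):\chi(\mathcal O(i),v)=0\text{ for }i=0,1,2\},$$
with the symmetric pairing $(v,w)=-\chi(v,w)$. An element $v$ is a Hodge class if $\operatorname{ch}(v)$ is one. For a line $l\subset Y$, let $\lambda_1,\lambda_2\in\widetilde H$ be the projections of $[\mathcal O_l(1)]$ and $[\mathcal O_l(2)]$. They satisfy $\lambda_i^2=2$, $(\lambda_1,\lambda_2)=-1$ and $\operatorname{ch}(\lambda_i)\in\mathbb Q[h]$.

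**(S1)** [BLMS, Theorem 1.2 and Proposition 9.10]; see also [LPZ, §2.2]. Choose a line of $Y$ contained in no plane of $Y$. Projection from it gives a conic bundle over $\mathbb P^3$. Tilting twice the category of modules over its even Clifford algebra induces a stability condition $\sigma$ on $\mathrm{Ku}(Y)$. The central charge is $Z(w)=(\eta,w)$, where $\operatorname{Re}\eta$ and $\operatorname{Im}\eta$ form a basis of $\mathbb R\lambda_1+\mathbb R\lambda_2$.

**(S2)** [BLMNPS, Theorem 29.2 and the construction of the moduli spaces there]. Let $v\in\widetilde H$ be a primitive Hodge class with $v^2\geq0$. Assume that $\sigma$ is generic for $v$, that is, all semistable objects of class $v$ are stable. The stable objects of class $v$ and fixed phase form an open substack of the stack of complexes on $Y$. Its coarse space $M_\sigma(v)$ is a nonempty connected smooth projective variety.

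**(S3)** [FFZ, Theorem 1.5]. In the situation of (S2), the rational Chow motive of $M_\sigma(v)$ is a direct summand of a finite sum of Tate twists of motives of powers of $Y$.

### Descent to $K$

**Proposition 5.1.** *Let $Y/K$ be a smooth cubic fourfold with good reduction which contains a $K$-line. Let $\alpha\in H^4(Y_{\mathbb C},\mathbb Z(2))$ be a Hodge class whose $\ell$-adic image is Galois invariant. Then there exist a pure, smooth, projective, geometrically connected $K$-variety $M$ and a perfect complex $\mathcal E$ on $M\times Y$ such that*
$$c_2(\mathcal E_y)\in-\alpha+\mathbb Qh^2\quad\text{in cohomology, for all }y\in M(\bar K).$$

*Proof.* **The Mukai vector.** The integral cohomology of $Y_{\mathbb C}$ is torsion-free and lies in even degrees. So the Atiyah–Hirzebruch spectral sequence degenerates, and some class in $K_{\rm top}(Y_{\mathbb C})$ has Chern character $\alpha$ plus terms of higher degree. Subtracting an integral combination of $[\mathcal O],[\mathcal O(1)],[\mathcal O(2)]$, we get $v\in\widetilde H$ with
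$$\operatorname{ch}(v)\in\alpha+\mathbb Q[h].\tag{5.1}$$
Add a multiple of $\lambda_2$ to arrange that $(\lambda_1,v)=1$. The vector $\lambda_1+2\lambda_2$ is orthogonal to $\lambda_1$ and has square 6. Adding a large multiple of it, we also get $v^2>0$. Now $v$ is a primitive Hodge class, and (5.1) still holds.

**Genericity.** The variety of lines of $Y$ is smooth, geometrically connected, and has a $K$-point. As $K$ is a local field, its $K$-points are Zariski dense. So we can choose a $K$-line contained in no plane of $Y_{\mathbb C}$. Let $\sigma$ be the stability condition given by (S1) for this line.

A strictly semistable object of class $v$ would have a Jordan–Hölder factor of class $w$ with $Z(w)=rZ(v)$ and $0<r<1$. The description of $Z$ then gives $(\lambda_1,w)=r(\lambda_1,v)=r$, which is not an integer. So there is no such object, and (S2) and (S3) apply.

**Descent.** The conic bundle and its Clifford algebra are defined over $K$. The tilts and the central charge are defined by ranks and degrees of Chern characters. Hence Galois conjugation of complexes on $Y_{\bar K}$ preserves $\sigma$-stability and phases. It also preserves the property of having class $v$. Indeed, this property is detected by the $\ell$-adic Chern character, and $\operatorname{ch}(v)$ is invariant by (5.1).

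The perfect complexes on $Y$ without negative self-extensions form an algebraic stack locally of finite type over $K$ [Li]. The open substack given by (S2) over $\bar K$ is Galois stable, so it descends to an open substack $\mathfrak M$ over $K$. Stable objects are simple, so $\mathfrak M$ is a $\mathbb G_m$-gerbe over an algebraic space $M$ with $M_{\bar K}=M_\sigma(v)$. Thus $M$ is a smooth projective geometrically connected $K$-variety.

**The universal complex.** Let $\mathcal U$ be the universal complex on $\mathfrak M\times Y$. It has weight 1 for $\mathbb G_m$. The class $\lambda_1$ comes from $K_0(Y)$, because $Y$ contains a $K$-line. The determinant of cohomology of $\lambda_1^\vee\otimes\mathcal U$ along $Y$ is a line bundle on $\mathfrak M$ of weight $\chi(\lambda_1,v)=-1$. So the gerbe is trivial. Pulling $\mathcal U$ back along a section gives $\mathcal E$. The formula for $c_2$ follows from (5.1).

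**Purity.** The correspondences in (S3) are defined over a finite extension $K'$ of $K$. So, as a representation of $\mathrm{Gal}(\bar K/K')$, the space $H^i(M_{\bar K},\mathbb Q_\ell)$ embeds in a sum of spaces $H^{i+2n}(Y^r_{\bar K},\mathbb Q_\ell(n))$. These are unramified and pure of weight $i$, by good reduction and the Weil conjectures. Some positive power of $\phi$ fixes $K'$, so $M$ is pure. ∎

## 6. Specialization without good reduction

Let $k_m$ be the extension of $k$ of degree $m$.

**Proposition 6.1.** *Let $\mathcal Y$ be smooth and projective over $\mathcal O_K$, with generic fibre $Y$ and special fibre $X$. Let $M/K$ be pure, smooth, projective and geometrically connected, and let $\mathcal E$ be a perfect complex on $M\times Y$. Let*
$$\gamma\in H^4(Y_{\bar K},\mathbb Q_\ell(2))=H^4(\bar X,\mathbb Q_\ell(2))$$
*be the common value of $c_2(\mathcal E_y)$ for $y\in M(\bar K)$. Then, for all sufficiently large $m$, the class $\gamma$ comes from $CH^2(X_{k_m})$.*

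*Proof.* Write $[\mathcal E]=[V_0]-[V_1]$, with vector bundles $V_i$ on $M\times Y$. There is a flat projective $\mathcal O_K$-model $\mathcal M$ of $M$ such that both $V_i$ extend to coherent sheaves $\mathcal V_i$ on $\mathcal M\times_{\mathcal O_K}\mathcal Y$ that are flat over $\mathcal M$. To construct it, start with any projective model and any coherent extensions. Then take the closure of $M$ in the fibre product of the two relative Quot schemes. The $\mathcal V_i$ are perfect complexes, since $\mathcal Y$ is smooth.

We claim that $\mathcal M(k_m)\neq\emptyset$ for all large $m$. The element $\phi$ defines a continuous section of $\mathrm{Gal}(\bar K/K)\to\mathrm{Gal}(\bar k/k)$. Through this section, the nearby cycle sheaves $R^j\Psi\mathbb Q_\ell$ descend to constructible sheaves on $\mathcal M_k$. Proper base change and the Grothendieck trace formula give
$$\sum_i(-1)^i\operatorname{Tr}\big(\phi^m\mid H^i(M_{\bar K},\mathbb Q_\ell)\big)=\sum_{y\in\mathcal M(k_m)}\ \sum_j(-1)^j\operatorname{Tr}\big(\phi^m\mid (R^j\Psi\mathbb Q_\ell)_{\bar y}\big).$$
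Put $d=\dim M$. By purity and geometric connectedness, the left side is $q^{md}+O(q^{m(d-1/2)})$. It is therefore nonzero for large $m$, and the sum on the right cannot be empty. This proves the claim.

For $y\in\mathcal M(k_m)$, put
$$z=c_2\big([\mathcal V_{0,y}]-[\mathcal V_{1,y}]\big)\in CH^2(X_{k_m}).$$
As $\mathcal M$ is flat over $\mathcal O_K$, the geometric point $\bar y$ is the reduction of a point of $\mathcal M(\mathcal O_{K'})$, for some finite extension $K'/K$. Pull the $\mathcal V_i$ back to $\mathcal Y_{\mathcal O_{K'}}$ along this point. Chern classes commute with specialization, so $z$ has class $\gamma$. ∎

## 7. Proof of Theorem A

**Assertion 1 over a finite field.** By (3.1), we must show that $N(X)=CH^2(X)$. By Lemma 3.1 we may regard both as lattices in $CH^2(X)_{\mathbb Q}$. We use the following observation.

$(*)$ *If $a\in N(X)$ and $a_{k_m}\in CH^2(X_{k_m})$ for all large $m$, then $a\in CH^2(X)$.*

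Indeed, pushing forward shows that $ma$ and $(m+1)a$ lie in $CH^2(X)$ for large $m$.

By the Lang–Weil estimates, $F(k_m)\ne\emptyset$ for all large $m$. By $(*)$, it therefore suffices to treat cubics containing a $k$-line.

Choose a basis of $N(X)$ containing $h^2$, and let $a$ be any other member of this basis. Proposition 4.1 gives a lift $\mathcal Y/\mathcal O_K$ of $X$, where $K$ has residue field $k$, and a lift $\mathcal L$ of $\Phi(a)$. By Hensel's lemma, $Y=\mathcal Y_K$ contains a $K$-line.

By [BD], there is a unique integral Hodge class $\alpha$ on $Y_{\mathbb C}$ with $\Phi(\alpha)=c_1(\mathcal L_{\mathbb C})$. By (2.2), its $\ell$-adic image is Galois invariant and specializes to the class of $a$.

Apply Propositions 5.1 and 6.1. For every large $m$ we get $z\in CH^2(X_{k_m})$ such that the $\ell$-adic class of $a_{k_m}+z$ lies in $\mathbb Qh^2$. Lemma 3.1(3), applied over $k_m$, gives $a_{k_m}+z\in\mathbb Zh^2$. So $a_{k_m}\in CH^2(X_{k_m})$, and $(*)$ gives $a\in CH^2(X)$. Hence $N(X)=CH^2(X)$.

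**Assertion 1 over an algebraically closed field.** Take a basis element $a\neq h^2$ as before, and lift $(X,\Phi(a))$ by Proposition 4.1. The generic fibre and its line bundle are defined over a finitely generated field of characteristic 0. By [BD] and Voisin's theorem [Vo], after a finite extension of $K$ there is a cycle $z$ on the generic fibre with $\Phi(z)=c_1(\mathcal L)$ in cohomology. The residue field is still $k$. The specialization of $z$ has the same $\ell$-adic class as $a$, so it equals $a$ by Lemma 3.1(3).

From now on $k$ is finite.

**Assertion 2.** By assertion 1 and Lemma 3.1, $CH^2(X)\subset CH^2(\bar X)$ is an inclusion of lattices which is injective modulo every prime. So the quotient is torsion-free. Its subgroup $CH^2(\bar X)^G/CH^2(X)$ is torsion by a norm argument, hence zero.

**Assertion 3.** The Hochschild–Serre spectral sequence gives $H^4(X,\mathbb Z_\ell(2))=H^4(\bar X,\mathbb Z_\ell(2))^G$. By assertion 1 and Lemma 3.1(1), the map $CH^2(X)\otimes\mathbb Z_\ell\to H^4(\bar X,\mathbb Z_\ell(2))$ of finite free modules is injective modulo $\ell$. So it is injective with torsion-free cokernel. By the rational Tate conjecture [Ch, MP, AKPW], its image has finite index in the invariants. Hence the image equals the invariants.

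**Assertion 4.** The $W$-module $H^4_{\rm cris}(X/W)$ is free, with reduction $H^4_{\rm dR}(X/k)$. As above, the crystalline cycle map is injective with torsion-free cokernel. It remains to compare ranks.

The $\mathbb Z_p$-rank of $H^4_{\rm cris}(X/W)^{\varphi=p^2}$ is at most the multiplicity $\mu$ of $q^2$ as an eigenvalue of the linear Frobenius. By [KM] and (2.2), $\mu$ is also the multiplicity of $q$ on $H^2(\bar F,\mathbb Q_\ell)$. By assertion 3 and (2.2), the Tate conjecture holds for divisors on $F$. For divisors, it implies that the generalized eigenspace for $q$ is the eigenspace [Ta, Theorem 2.9]. Hence
$$\mu=\dim H^4(\bar X,\mathbb Q_\ell(2))^G=\operatorname{rk}CH^2(X).\qquad∎$$

## 8. Proof of Theorem B

### 8.1. Failure at 3

We twist the cubic fourfolds with a determinantal hyperplane section studied in [HT].

An infinite finitely generated field $k$ has a central division algebra $D$ of degree 3. To see this, write $k$ as the function field of a smooth variety over a global field $k_0$. Choose a closed point with residue field $k'$ separable over $k_0$. By class field theory there is an algebra of degree 3 over $k_0$ with invariants $\pm1/3$ at two places that split completely in $k'$. It does not split over $k'$. Since the Brauer group of the regular local ring at this point injects into $\operatorname{Br}k$, it does not split over $k$.

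Identify $D\otimes\bar k$ with $\operatorname{End}(\bar k^3)$. Let $V\subset D$ be a general subspace of dimension 5. The matrices of rank one have codimension 4. By Bertini's theorem, the cubic threefold $Y=\{\mathrm{Nrd}=0\}\subset\mathbb P(V)$ is therefore smooth outside finitely many points of rank one. Define
$$X=\{\mathrm{Nrd}(x)+t\,Q(x,t)=0\}\subset\mathbb P(V\oplus k),$$
where $Q$ is a general quadratic form.

This cubic is smooth. Indeed, being singular at a given point with $t\neq0$ imposes six independent conditions on $Q$. Along $t=0$, it suffices that $Q$ does not vanish at the singular points of $Y$.

Let $S$ be the Severi–Brauer surface that parametrizes, over $\bar k$, the two-dimensional subspaces $\Pi\subset\bar k^3$. Since $D$ is not split, every line bundle on $S$ has degree divisible by 3. Let $\mathcal T\subset S\times X$ be the closure of
$$\{(\Pi,y):y\in Y\text{ has rank }2,\ \ker y\subset\Pi\}.$$
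It is defined over $k$ and has codimension 2. The class $T=[\mathcal T]_*(s)\in CH^2(\bar X)$ does not depend on $s\in S(\bar k)$, so it is Galois invariant.

Applying $\Phi$ on the second factor to $[\mathcal T]$ gives a line bundle $\mathcal N$ on $S\times F$. Over $\bar k$ it has the form $\mathcal O(d)\boxtimes\Phi(T)$. For lines $l'\subset\bar S$ and $l\subset\bar X$, we have $d=[\mathcal T]_*(l')\cdot l$. The general fibre of $\mathcal T\to Y$ is a line in $\bar S$, so $[\mathcal T]_*(l')=[Y]=h$. Hence $d=1$.

Suppose that $m\Phi(T)$ comes from some $L\in\operatorname{Pic}F$. Then the direct image of $\mathcal N^m\otimes L^{-1}$ is a line bundle of degree $m$ on $S$. Thus $3\mid m$. In particular, $T$ does not come from $CH^2(X)$.

Assume now that $\operatorname{char}k\neq3$. By Lemma 2.2, $\operatorname{Pic}\bar F$ is finitely generated, so $\operatorname{Pic}\bar F\otimes\mathbb Z_3$ injects into $H^2(\bar F,\mathbb Z_3(1))$. If the class of $T$ vanished in $Z_3(X)$, then $\Phi(T)$ would have finite order prime to 3 in $\operatorname{Pic}\bar F/\operatorname{Pic}F$. We have just excluded this. ∎

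### 8.2. Failure at 2

We use a topological constraint on real algebraic cycles, of the kind studied in [BW].

Let $X_0$ be a smooth real cubic close to $x_0(x_1^2+\dots+x_5^2-x_0^2)=0$. Then $X_0(\mathbb R)=\Sigma\sqcup\mathbb{RP}^4$, where $\Sigma$ is a 4-sphere. Let $X_t$ range over a small ball of smooth real cubics around $X_0$. The spaces $X_t(\mathbb C)$ can be identified equivariantly for $\Gamma=\mathrm{Gal}(\mathbb C/\mathbb R)$. Put $H=H^4(X_t(\mathbb C),\mathbb Z)$ and $\delta=[\Sigma]\in H^\Gamma$. We have $\langle\delta,\delta\rangle=2$ and $\langle\delta,h^2\rangle=0$.

**An obstruction.** Choose $x\in\Sigma$ and $x'\in\mathbb{RP}^4$. The difference of the restrictions to these two points is a homomorphism
$$\varepsilon:H^4_\Gamma(X_t(\mathbb C),\mathbb Z)\to H^4(\Gamma,\mathbb Z)=\mathbb Z/2 .$$
The odd cohomology of $X_t(\mathbb C)$ vanishes. Also $H^2(\Gamma,H^2(X_t(\mathbb C),\mathbb Z))=0$, since conjugation acts on $H^2\simeq\mathbb Z$ by $-1$. So the kernel of $H^4_\Gamma\to H$ consists of classes pulled back from a point. Hence $\varepsilon$ is well defined on the image of $H^4_\Gamma$ in $H$. That image contains the following classes.

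* *Classes of real algebraic cycles*, on which $\varepsilon=0$. Indeed, $x$ and $x'$ can be moved off the support of the cycle within their components.
* *Elements of $2H^\Gamma$*, on which $\varepsilon=0$. They are images of transfers from $H$, and transfers restrict to zero at a fixed point.
* *The class $\delta$*, with $\varepsilon(\delta)=1$. Conjugation acts by $-1$ on the oriented rank 4 normal bundle of $\Sigma$, so $\Sigma$ has an equivariant Thom class. It restricts to zero at $x'$. At $x$ it restricts to the Euler class of four copies of the sign representation, which is nonzero.

So if $a\in\delta+2H^\Gamma$, no odd multiple of $a$ is the class of a real algebraic cycle on any $X_t$.

**Making such a class Hodge.** Let $\omega_t$ be a generator of $H^{3,1}(X_t)$ which is defined over $\mathbb R$ as an algebraic de Rham class and depends smoothly on $t$. Then $\langle u,\omega_t\rangle$ is real for all $u\in H^\Gamma_{\mathbb R}$.

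The space $H^\Gamma_{\mathbb R}$ contains the positive definite plane spanned by $h^2$ and $\delta$. The form is negative definite on the real part of $H^{3,1}\oplus H^{1,3}$. So $H^\Gamma_{\mathbb R}\cap H^{2,2}(X_0)$ has dimension at least 2. Choose $u\neq0$ in it, orthogonal to $h^2$.

By Lemma 2.1, the function $t\mapsto\langle u,\omega_t\rangle$ vanishes at $0$ with nonzero differential. So it takes both signs. The rays through elements of $\delta+2H^\Gamma$ are dense in $H^\Gamma_{\mathbb R}$. Hence, for some $a\in\delta+2H^\Gamma$, the function $\langle a,\omega_t\rangle$ also takes both signs, and it vanishes at some $t$. By [Vo], $a$ is the class of a complex cycle on this $X_t$. Adding the conjugate cycle shows that $2a$ is the class of a real cycle.

**Passing to a number field.** Spread $X_t$ and this real cycle out over a smooth $\mathbb Q$-variety. Its real algebraic points are dense in its real points. A nearby such point gives a cubic $X$ in our ball, defined over a number field $k\subset\mathbb R$, on which $2a$ is the class of a cycle over $k$. Thus $a\in H^4(\bar X,\mathbb Z_2(2))^G$. If $a$ vanished in $Z_2(X)$, an odd multiple of $a$ would be the class of a cycle over $k$. This is impossible. ∎

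### 8.3. The upper bound

By Theorem A we may assume that $k$ is infinite. Let $\ell\neq3$. A smooth cubic surface section of $X$ has 27 lines, so $X$ acquires a line over a separable extension $k'$ of degree prime to $\ell$. A norm argument shows that $Z_\ell(X)$ embeds in $Z_\ell(X_{k'})$. So we may assume that $F(k)\ne\emptyset$.

Then $\operatorname{Pic}F=(\operatorname{Pic}\bar F)^G$. Put $\Lambda=H^4(\bar X,\mathbb Z_\ell(2))^G$. The rational Tate conjecture [An, MP], the Kummer sequence and (2.2) give
$$\operatorname{Pic}F\otimes\mathbb Z_\ell=\Phi(\Lambda).$$
Write $\Lambda=\mathbb Z_\ell h^2\oplus\Lambda_0$, where $\Lambda_0$ is orthogonal to $h^2$. Let $I\subset\Lambda$ be the image of $CH^2(X)\otimes\mathbb Z_\ell$. It is closed and contains $h^2$.

Let $g=\Phi(h^2)$ be the Plücker class, and let $(\ ,\ )_F$ be the Beauville–Bogomolov form. We recall the standard identities for $F$ (see [BD]), which hold in positive characteristic by specialization. The form is even, and
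$$(g,g)_F=6,\qquad\int_F x^4=3(x,x)_F^2,\qquad\int_F c_2(F)\,x^2=30(x,x)_F.$$
If $b$ is orthogonal to $h^2$, then $(\Phi(a),\Phi(b))_F=-\langle a,b\rangle$ for all $a$.

Let $L\in\operatorname{Pic}F$, and write $c_1(L)=\alpha=\Phi(a)$. Put $E=R\rho_*\pi^*L$, a perfect complex on $X$. Let $b\in H^4(\bar X,\mathbb Q_\ell(2))$ be orthogonal to $h^2$, so that $hb=0$, and put $\beta=\Phi(b)$. We have $c_1(T_{P/F})=2h-g$. Grothendieck–Riemann–Roch gives
$$
\begin{aligned}
\langle\operatorname{ch}_2(E),b\rangle&=\int_Fe^\alpha\operatorname{td}(F)\,\frac{g}{e^g-1}\,\beta\\
&=\int_F\Big(\frac{\alpha^3}6-\frac{\alpha^2g}4+\frac{\alpha\,(g^2+c_2(F))}{12}-\frac{g\,c_2(F)}{24}\Big)\beta\\
&=-n(a)\langle a,b\rangle,
\end{aligned}
$$
where
$$n(a)=3+\tfrac12(\alpha,\alpha)_F-\tfrac12(\alpha,g)_F .$$

Let $a_0$ be the component of $a$ in $\Lambda_0$. The computation shows that the component of $c_2(E)$ in $\Lambda_0$ is $n(a)a_0$. So $n(a)a_0\in I$. By continuity this holds for all $a\in\Lambda$. In particular,
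$$\big(3-\tfrac12\langle a,a\rangle\big)\,a\in I\qquad\text{for all }a\in\Lambda_0.\tag{8.1}$$

If $\ell\ge5$, the coefficient in (8.1) is a unit for at least one of $a$ and $2a$. Hence $I=\Lambda$.

If $\ell=2$, then (8.1) shows that $I$ contains every $a\in\Lambda_0$ for which $\frac12\langle a,a\rangle$ is even. In particular it contains $2\Lambda_0$. So $Z_2(X)$ is a quotient of $(\Lambda_0/2\Lambda_0)/U$, where $U$ is the span of the zeros of the quadratic form $\frac12\langle a,a\rangle\bmod2$. A complement to $U$ is anisotropic over $\mathbb F_2$, so it has dimension at most 2. ∎
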